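\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\BC{\mathbb{C}}
\newcommand\BD{\mathbb{D}}
\newcommand\BT{\mathbb{T}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\cD{\overline{\mathbb{D}}}
\newcommand\cL{\mathcal{L}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\e{\mathrm{e}}
\newcommand\vp{\varphi}
\newcommand\vep{\varepsilon}
\newcommand\norm[2]{\Vert #1\Vert_{#2}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Composition operators on the bidisc]
{Composition operators\\ on Hardy spaces of the bidisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

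\begin{abstract}
In this paper we characterise the holomorphic self-maps of the bidisc that induce a bounded, or a compact, composition operator on $H^p(\BD^2)$, $2\leq p<\infty$. No boundary regularity is assumed. We prove that it suffices to test the operator on reproducing kernels or, equivalently, to test the pull-back measure on single Carleson boxes, and we obtain two-sided estimates for the norm and the essential norm. This extends previous results for smooth symbols. The range is sharp: the test fails on the bidisc for every $p<2$, and on $\BD^n$, $n\geq 3$, for every finite $p$. In particular, some composition operator on the bidisc is compact on $H^p$ for all $p$ in $[2,\infty)$ and unbounded for all $p<2$.
\end{abstract}

\maketitle

\section{Introduction}\label{s: Introd}

This paper concerns the composition operators $C_\vp f=f\circ\vp$ on the Hardy spaces of the polydisc $\BD^n$. We have two aims. The first is to decide which holomorphic self-maps $\vp$ of the bidisc induce a bounded, or a compact, operator on $H^2(\BD^2)$. The second is to find all the dimensions and exponents for which the resulting criterion is valid.

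When $n=1$ every composition operator is bounded, by Littlewood's subordination principle, and J.H.~Shapiro \cite{S} computed the essential norm on $H^2(\BD)$. When $n=2$ even the map $(z_1,z_2)\mapsto(z_1,z_1)$ induces an unbounded operator. The study of the polydisc goes back at least to \cite{SS}; see also \cite{CM}. It has followed two lines, and it is useful to compare them.

The first line relies on Carleson measures. If $C_\vp$ is bounded on $H^p(\BD^2)$, then the boundary values of $\vp$ satisfy the \emph{box condition}
\begin{equation}\label{f: box}
\sigma\bigl\{\eta\in\BT^2: |\vp_1(\eta)-\zeta_1|<\delta_1,\ |\vp_2(\eta)-\zeta_2|<\delta_2\bigr\}
\leq C\,\delta_1\delta_2
\end{equation}
for all $\zeta$ in $\BT^2$ and $\delta_1,\delta_2>0$; here $\sigma$ is the Haar measure. This is a condition on the pull-back measure of $\vp$. For general measures on the bidisc, L.~Carleson \cite{C} showed that the box condition does not imply the embedding of the Hardy space. S.-Y.A.~Chang \cite{Ch} proved that for separately harmonic functions the right condition involves all open subsets of $\BT^2$, and a criterion for composition operators in terms of Chang's condition is stated by F.~Jafari \cite{J}. Chang's condition is sufficient, but it is hard to verify. Its necessity for holomorphic functions was recorded as an open question in \cite{CD}, and has recently been disproved in \cite{X}. Thus, for general measures, the holomorphic embedding lies strictly between the two geometric conditions, and this line of research does not settle the problem.

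The second line assumes that $\vp$ is smooth up to the boundary. After the work of H.~Koo, M.~Stessin and K.~Zhu \cite{KSZ} and of F.~Bayart \cite{B1}, a criterion on the bidisc was obtained by \L.~Kosi\'nski \cite{K}, and one on the tridisc by Bayart \cite{B2}. See \cite{BD,Do} for recent results on Bergman spaces and on compactness. These criteria are explicit, but they involve derivatives of $\vp$ on the boundary, and have no meaning for a general symbol.

We prove that \eqref{f: box} is \emph{sufficient} for the boundedness of $C_\vp$ on $H^p(\BD^2)$, for every holomorphic self-map $\vp$ and every $p$ in $[2,\infty)$. More precisely, if $k_a$ denotes the normalised Szeg\H o kernel, then
$$
\sup_{a\in\BD^2}\norm{k_a\circ\vp}{2}^2
\leq \norm{C_\vp}{H^p\to H^p}^p
\leq C\sup_{a\in\BD^2}\norm{k_a\circ\vp}{2}^2,
$$
where $C$ is an absolute constant. The essential norm satisfies a similar estimate, so that $C_\vp$ is compact if and only if the left hand side of \eqref{f: box} is $o(\delta_1\delta_2)$, uniformly in $\zeta$, as $\min(\delta_1,\delta_2)$ tends to $0$ (see Theorem~\ref{t: main}).

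The proof exploits the fact that a pull-back measure is not an arbitrary measure: it satisfies the sub-mean value inequality for plurisubharmonic functions. Hence we need not majorise $|f|^p$ by test functions. It is enough to majorise its Levi form, and this can be done one variable at a time (see Section~\ref{s: Jensen}). What remains is a Carleson embedding in the other variables, which on the bidisc is the classical one. Comparisons of Laplacians are a familiar tool in this area; see the use of the Littlewood--Paley identity in \cite{S} and of Uchiyama's lemma in \cite{PTW}.

As to our second aim, in Section~\ref{s: failure} we show that the box condition characterises the bounded composition operators on $H^p(\BD^n)$, $0<p<\infty$, \emph{if and only if} either $n=1$, or $n=2$ and $p\geq2$. We construct a self-map of the bidisc whose composition operator is compact for $p\geq 2$ and unbounded for $p<2$. Consequently no criterion that is independent of $p$, such as Chang's condition, can be necessary and sufficient on the bidisc for all $p$ in $(1,\infty)$. The construction is modelled on Carleson's \cite{C}. Measures of Carleson's type for which $H^2(\BD^2)$ embeds are produced in \cite{X}; our additional task is to work within the class of pull-back measures. We do not obtain a geometric criterion when $p<2$ or $n\geq3$, although Proposition~\ref{p: one variable} gives a testing condition for $p=2$ in every dimension.

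Throughout, $C$ denotes a constant whose value may change at each occurrence. It depends at most on $n$, unless a subscript indicates otherwise.

\section{Notation, terminology and preliminary results}\label{s: notation}

We write $\sigma$ for the Haar probability measure on a torus of any dimension, $\sigma_r$ for its image on $r\BT^n$, and $\wrt A$ for the normalised area measure on $\BD$. If $f$ is holomorphic on $\BD^n$, with values in $\BC$ or in a Euclidean space $\BC^d$, then
$$
\norm{f}{p}^p:=\sup_{r<1}\int|f|^p\wrt\sigma_r .
$$
The space $H^p(\BD^n)$ consists of the scalar $f$ with $\norm{f}{p}<\infty$. For $a$ in $\BD^n$ and $z$ in $\cD^n$ set
$$
k_a(z):=\prod_{j=1}^n\frac{(1-|a_j|^2)^{1/2}}{1-\bar a_jz_j},
\qquad P_a(z):=|k_a(z)|^2,
\qquad |a|_\infty:=\max_j|a_j|.
$$
The same symbols are used when $n=1$. To a finite positive measure $\mu$ on $\cD^n$ we associate
$$
Q_\mu(a):=\int P_a\wrt\mu,\qquad
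K(\mu):=\sup_{a\in\BD^n}Q_\mu(a),\qquad
K_\infty(\mu):=\limsup_{|a|_\infty\to1}Q_\mu(a).
$$
Since $Q_\mu$ is locally bounded, $K(\mu)$ is finite if and only if $K_\infty(\mu)$ is.

Suppose that $\vp:\BD^m\to\BD^n$ is holomorphic. Its \emph{pull-back measure} $\mu_\vp$ is the image of $\sigma$ under the radial limit of $\vp$. We abbreviate $Q_{\mu_\vp}$, $K(\mu_\vp)$ and $K_\infty(\mu_\vp)$ to $Q_\vp$, $K(\vp)$ and $K_\infty(\vp)$. Thus $Q_\vp(a)=\norm{k_a\circ\vp}{2}^2$.

\begin{remark}\label{r: continuity}
Suppose that $\rho<1$. The function $(a,z)\mapsto P_a(z)$ extends continuously to $\cD^n\times\rho\cD^n$, and vanishes where $|a|_\infty=1$. Hence, if $\mu$ is supported in $\rho\cD^n$, then $Q_\mu$ is continuous on $\cD^n$ and $K_\infty(\mu)=0$. Furthermore, weak$^*$ convergence of probability measures on $\rho\cD^n$ implies uniform convergence of the functions $Q_\mu$.
\end{remark}

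For $\zeta$ in $\BT^n$ and $\delta$ in $(0,\infty)^n$, the \emph{box} $S(\zeta,\delta)$ is the set of all $z$ in $\cD^n$ such that $|z_j-\zeta_j|<\delta_j$ for every $j$. Denote by $[\mu]$ the supremum of $\mu\bigl(S(\zeta,\delta)\bigr)/(\delta_1\cdots\delta_n)$ over all boxes, and by $[\mu]_\infty$ the upper limit of this ratio as $\min_j\delta_j$ tends to $0$. The next two lemmata are standard.

\begin{lemma}\label{l: boxes}
Suppose that $\mu$ is a finite positive measure on $\cD^n$. Then
$$
C^{-1}[\mu]\leq K(\mu)\leq C\,[\mu]
\qquad\hbox{and}\qquad
C^{-1}[\mu]_\infty\leq K_\infty(\mu)\leq C\,[\mu]_\infty .
$$
\end{lemma}

\begin{proof}
In one variable, write $a=(1-\delta)\zeta$, with $0<\delta\leq1$. Then
$\max(\delta,|z-\zeta|/2)\leq|1-\bar az|\leq\delta+|z-\zeta|$, whence
\begin{equation}\label{f: kernel box}
\frac{1}{4\delta}\,\mathbf 1_{S(\zeta,\delta)}
\leq P_a
\leq C\sum_{l=0}^\infty2^{-l}\,\frac{\mathbf 1_{S(\zeta,2^l\delta)}}{2^l\delta}.
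\end{equation}
If $\delta>1$, then the left hand inequality holds with $a=0$. We take products over the coordinates and integrate. This gives the first assertion. If $[\mu]$ is finite, then the second follows by dominated convergence; otherwise all four quantities are infinite.
\end{proof}

\begin{lemma}\label{l: Carleson}
Suppose that $\nu$ is a finite positive measure on $\BD$, that $h$ is continuous and nonnegative on $\cD$, and that $\log h$ is subharmonic or identically $-\infty$. The following hold:
\begin{enumerate}
\item[(i)] $\displaystyle\int h\wrt\nu\leq C\,K(\nu)\int_\BT h\wrt\sigma$;
\item[(ii)] if $0<R<1$ and $R':=(3+R)/4$, then
$$
\int_{|z|>R'}h\wrt\nu\leq C\sup_{|b|>R}Q_\nu(b)\int_\BT h\wrt\sigma .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Carleson's embedding theorem \cite[Ch.~II]{G} states that $\int|g|^2\wrt\nu\leq C\,[\nu]\,\norm{g}{2}^2$ for all $g$ in $H^2(\BD)$. The outer function $g$ with $|g|^2=h+\vep$ on $\BT$ satisfies $|g|^2\geq h$ on $\BD$. Letting $\vep$ tend to $0$, we get $\int h\wrt\nu\leq C\,[\nu]\int_\BT h\wrt\sigma$, and (i) follows from Lemma~\ref{l: boxes}.

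To prove (ii), denote by $\nu'$ the restriction of $\nu$ to $\{|z|>R'\}$, and by $\kappa$ the supremum in the statement. If $\delta<1-R$, then $\nu\bigl(S(\zeta,\delta)\bigr)\leq4\kappa\delta$, by \eqref{f: kernel box}. If $\delta\geq1-R$, then $S(\zeta,\delta)\cap\{|z|>R'\}$ is covered by at most $C\delta/(1-R)$ boxes of radius $(1-R)/2$. Therefore $[\nu']\leq C\kappa$, as required.
\end{proof}

\begin{definition}
A \emph{Jensen measure with centre} $c$ is a probability measure $\mu$, with compact support in $\BD^n$, such that $u(c)\leq\int u\wrt\mu$ for every continuous plurisubharmonic function $u$ on $\BD^n$.
\end{definition}

If $\vp:\BD^m\to\BD^n$ is holomorphic and $r<1$, then the image $\mu_{\vp,r}$ of $\sigma_r$ under $\vp$ is a Jensen measure with centre $\vp(0)$. Furthermore,
\begin{equation}\label{f: dilates}
\norm{f\circ\vp}{p}^p=\sup_{r<1}\int|f|^p\wrt\mu_{\vp,r}
\qquad\hbox{and}\qquad
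Q_\vp=\sup_{r<1}Q_{\mu_{\vp,r}}.
\end{equation}

\section{An estimate for Jensen measures}\label{s: Jensen}

In this section we prove the inequality on which all our positive results rest. We assume that $2\leq p<\infty$ and that $f$ is holomorphic in a neighbourhood of $\cD^n$. Set
$$
h_j:=\frac{p^2}{4}\,|f|^{p-2}\,|\partial_jf|^2,\qquad j=1,\ldots,n,
$$
where $|f|^{p-2}$ stands for $1$ if $p=2$. For $a$ in $\BD$, denote by $z^{j,a}$ the point obtained from $z$ by replacing $z_j$ with $a$. The Hardy--Stein identity in one variable reads
$$
\norm{g}{p}^p=|g(0)|^p+\frac{p^2}{4}\int_\BD|g(a)|^{p-2}\,|g'(a)|^2\,\log\frac1{|a|^2}\wrt A(a).
$$
We apply it in the $j$th variable and integrate in the others. Since $1-t\leq\log(1/t)$, we obtain
\begin{equation}\label{f: HS}
\int_\BD(1-|a|^2)\int_{\BT^n}h_j(\zeta^{j,a})\wrt\sigma(\zeta)\wrt A(a)\leq\norm{f}{p}^p .
\end{equation}

\begin{theorem}\label{t: Jensen}
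Suppose that $\mu$ is a Jensen measure on $\BD^n$ with centre $c$. Then
$$
\int|f|^p\wrt\mu
\leq|f(c)|^p+20\,n\sum_{j=1}^n\int_\BD(1-|a|^2)\int P_a(z_j)\,h_j(z^{j,a})\wrt\mu(z)\wrt A(a).
$$
\end{theorem}

We need a form of the sub-mean value inequality.

\begin{lemma}\label{l: mean}
Suppose that $h$ is positive on $\BD$ and that $\log h$ is subharmonic. Then
$$
h(z)\leq5\int_\BD P_a(z)^3\,h(a)\,(1-|a|^2)\wrt A(a)\qquad\forall z\in\BD.
$$
\end{lemma}

\begin{proof}
The change of variables $a=(z+w)/(1+\bar zw)$ turns the integral into
$$
\int_\BD h\Bigl(\frac{z+w}{1+\bar zw}\Bigr)\,|1+\bar zw|^{-6}\,(1-|w|^2)^4\wrt A(w).
$$
The product of the first two factors is subharmonic in $w$, because its logarithm is, and its value at $0$ is $h(z)$. The last factor is radial and has integral $1/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: Jensen}]
For $v$ in $\BC^n$, write $\cL_vu:=\sum_{i,j}\partial_i\bar\partial_ju\;v_i\bar v_j$ for the Levi form of $u$. Since $p\geq2$, the function $|f|^p$ is of class $C^2$. By Schwarz's inequality,
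\begin{equation}\label{f: Levi f}
\cL_v|f|^p=\frac{p^2}{4}\,|f|^{p-2}\,\Bigl|\sum_{j=1}^nv_j\,\partial_jf\Bigr|^2
\leq n\sum_{j=1}^nh_j\,|v_j|^2 .
\end{equation}
Fix $\vep>0$, and define
$$
h_j^\vep:=\frac{p^2}{4}\,\bigl(|f|^2+\vep\bigr)^{(p-2)/2}\,\bigl(|\partial_jf|^2+\vep\bigr).
$$
This function is smooth and positive, and majorises $h_j$. Its logarithm is plurisubharmonic, again because $p\geq2$.

Denote by $b_a$ the M\"obius map $t\mapsto(t-a)/(1-\bar at)$, and note that $|b_a'|=P_a$. Define
$$
W_{j,a}(z):=\bigl(1+|b_a(z_j)|^2\bigr)\,P_a(z_j)\,h_j^\vep(z^{j,a}).
$$
The logarithms of the second and the third factor are plurisubharmonic in $z$. Since $\cL_v\e^u\geq\e^u\,\cL_vu$ for every smooth real $u$,
\begin{align*}
\cL_vW_{j,a}(z)
&\geq W_{j,a}(z)\,\cL_v\log\bigl(1+|b_a(z_j)|^2\bigr)\\
&=W_{j,a}(z)\,\frac{P_a(z_j)^2\,|v_j|^2}{\bigl(1+|b_a(z_j)|^2\bigr)^2}\\
&\geq\frac12\,P_a(z_j)^3\,h_j^\vep(z^{j,a})\,|v_j|^2 .
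\end{align*}
Now set
$$
V(z):=10\,n\sum_{j=1}^n\int_\BD W_{j,a}(z)\,(1-|a|^2)\wrt A(a).
$$
On compact subsets of $\BD^n$ the derivatives of $W_{j,a}$ are bounded uniformly in $a$, so we may differentiate under the integral sign. Lemma~\ref{l: mean}, applied to $a\mapsto h_j^\vep(z^{j,a})$, gives
$$
\cL_vV\geq n\sum_{j=1}^nh_j^\vep\,|v_j|^2 .
$$
By \eqref{f: Levi f}, the function $V-|f|^p$ is plurisubharmonic on $\BD^n$. As $\mu$ is a Jensen measure and $V(c)\geq0$, we deduce that
$$
\int|f|^p\wrt\mu\leq|f(c)|^p+\int V\wrt\mu .
$$
To conclude, we use the bound $1+|b_a|^2\leq2$ and let $\vep$ tend to $0$.
\end{proof}

\section{Boundedness and compactness}\label{s: main}

We now turn to composition operators. Denote by $\norm{C_\vp}{}$ the norm of $C_\vp$ from $H^p(\BD^n)$ to $H^p(\BD^m)$, and by $\norm{C_\vp}{\mathrm{ess}}$ its distance from the compact operators.

\begin{theorem}\label{t: main}
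Suppose that $p$ is in $[2,\infty)$, that $m\geq1$, and that $\vp:\BD^m\to\BD^2$ is holomorphic. The following hold, with an absolute constant $C$:
\begin{enumerate}
\item[(i)] $C_\vp$ is bounded from $H^p(\BD^2)$ to $H^p(\BD^m)$ if and only if $K(\vp)<\infty$, or equivalently $[\mu_\vp]<\infty$. Furthermore
$$
K(\vp)\leq\norm{C_\vp}{}^p\leq C\,K(\vp);
$$
\item[(ii)] $C_\vp$ is compact if and only if $K_\infty(\vp)=0$, or equivalently $[\mu_\vp]_\infty=0$. Furthermore, if $C_\vp$ is bounded, then
$$
K_\infty(\vp)\leq\norm{C_\vp}{\mathrm{ess}}^p\leq C\,2^p\,K_\infty(\vp).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
In view of Lemma~\ref{l: boxes}, only the displayed estimates require proof.

First we prove (i). The function $f_a:=k_a^{2/p}$ has norm $1$ in $H^p(\BD^2)$, and $\norm{f_a\circ\vp}{p}^p=Q_\vp(a)$. This gives the left hand inequality.

Suppose now that $f$ is holomorphic near $\cD^2$. Fix $r<1$, and write $\mu$ for $\mu_{\vp,r}$ and $c$ for $\vp(0)$. By the usual pointwise estimate in $H^p(\BD^2)$ and the plurisubharmonicity of $P_c$,
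\begin{equation}\label{f: centre}
|f(c)|^p\leq P_c(c)\,\norm{f}{p}^p\leq Q_\mu(c)\,\norm{f}{p}^p\leq K(\vp)\,\norm{f}{p}^p .
\end{equation}
For $a$ in $\BD$, denote by $\nu_a$ the image of the measure $P_a(z_1)\wrt\mu(z)$ under $z\mapsto z_2$. By \eqref{f: dilates},
\begin{equation}\label{f: nu a}
Q_{\nu_a}(b)=Q_\mu(a,b)\leq Q_\vp(a,b)\qquad\forall b\in\BD.
\end{equation}
The function $h_1(a,\cdot)$ satisfies the assumptions of Lemma~\ref{l: Carleson}. Therefore
$$
\int P_a(z_1)\,h_1(a,z_2)\wrt\mu(z)
=\int h_1(a,\cdot)\wrt\nu_a
\leq C\,K(\vp)\int_\BT h_1(a,\cdot)\wrt\sigma .
$$
By \eqref{f: HS}, the term with $j=1$ in Theorem~\ref{t: Jensen} is at most $C\,K(\vp)\,\norm{f}{p}^p$. By symmetry, so is the term with $j=2$. Together with \eqref{f: centre}, this shows that
$$
\int|f|^p\wrt\mu\leq C\,K(\vp)\,\norm{f}{p}^p .
$$
Since $\mu$ has compact support, the estimate extends by dilation to all $f$ in $H^p(\BD^2)$. We take the supremum over $r$, and (i) follows.

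Next we prove (ii). As $|a|_\infty$ tends to $1$, the unit vectors $f_a$ tend to $0$ pointwise, hence weakly, for $H^p(\BD^2)$ is reflexive. Their images under a compact operator tend to $0$ in norm, and the left hand inequality follows.

To prove the other inequality, fix $R$ in $(0,1)$, and set $K_R:=\sup\{Q_\vp(a):|a|_\infty>R\}$ and $R':=(3+R)/4$. We estimate $\int h_1(a,\cdot)\wrt\nu_a$ by Lemma~\ref{l: Carleson}~(i) when $|a|>R$, and by Lemma~\ref{l: Carleson}~(ii) when $|a|\leq R$. By \eqref{f: nu a}, the mass of $\nu_a$ is at most $K(\vp)$, and in both cases
$$
\int h_1(a,\cdot)\wrt\nu_a
\leq C\,K_R\int_\BT h_1(a,\cdot)\wrt\sigma+K(\vp)\sup_{R'\cD^2}h_1 .
$$
Arguing as above, we see that for every polynomial $f$
\begin{equation}\label{f: tail}
\norm{f\circ\vp}{p}^p\leq C\,K_R\,\norm{f}{p}^p+|f(c)|^p+C\,K(\vp)\sup_{R'\cD^2}(h_1+h_2).
\end{equation}
For $s<1$, the dilation $D_sg(z):=g(sz)$ is a compact contraction on $H^p(\BD^2)$. We apply \eqref{f: tail} to $f=g-D_sg$, where $g$ is a polynomial with $\norm{g}{p}\leq1$. Then $\norm{f}{p}\leq2$. By Cauchy's estimates, the last two terms in \eqref{f: tail} tend to $0$ as $s$ tends to $1$, uniformly in $g$. Polynomials are dense in $H^p(\BD^2)$, so that
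$$
\norm{C_\vp}{\mathrm{ess}}^p\leq\limsup_{s\to1}\norm{C_\vp-C_\vp D_s}{}^p\leq C\,2^p\,K_R .
$$
It remains to let $R$ tend to $1$.
\end{proof}

\begin{remark}
The target space enters the proof only through \eqref{f: dilates} and the fact that the measures $\mu_{\vp,r}$ are Jensen measures. Thus the theorem remains true, with the same proof, if $H^p(\BD^m)$ is replaced by the Hardy space of a ball, or by a standard weighted Bergman space of a ball or a polydisc. In this case $\mu_\vp$ is the image under $\vp$ of the probability measure that defines the norm.
\end{remark}

In higher dimensions the same argument allows us to use reproducing kernels in one of the variables.

\begin{proposition}\label{p: one variable}
Suppose that $p=2$, that $n\geq2$, and that $\vp:\BD^m\to\BD^n$ is holomorphic. Denote by $T(\vp)$ the supremum of $\norm{(k_a\circ\vp_j)\,(g\circ\vp)}{2}^2$ over all $j$, all $a$ in $\BD$, and all unit vectors $g$ in $H^2(\BD^n)$ that do not depend on $z_j$. Then
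$$
T(\vp)\leq\norm{C_\vp}{}^2\leq(1+20\,n^2)\,T(\vp).
$$
\end{proposition}

\begin{proof}
The first inequality is clear, and so is the bound $K(\vp)\leq T(\vp)$. When $p=2$, $h_j(z^{j,a})$ is the square of the modulus of a holomorphic function that does not depend on $z_j$. Hence the second inequality follows from Theorem~\ref{t: Jensen}, \eqref{f: HS} and \eqref{f: centre}, which holds in every dimension.
\end{proof}

\section{Jensen measures and analytic discs}\label{s: discs}

Here we collect three constructions that will be used in the next section. By a \emph{disc} in $\rho\BD^n$ we mean a polynomial map $\psi:\BC\to\BC^n$ with $\psi(\cD)\subset\rho\BD^n$. Its \emph{centre} is $\psi(0)$.

We recall a theorem of E.A.~Poletsky \cite{P}: if $u$ is bounded and continuous on $\rho\BD^n$, then
$$
\widehat u(c):=\inf\Bigl\{\int u\wrt\mu_\psi:\ \psi\hbox{ is a disc in $\rho\BD^n$ with centre $c$}\Bigr\}
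$$
is plurisubharmonic on $\rho\BD^n$. Suppose that $\mu$ is a Jensen measure with centre $c$ and support in $\rho\BD^n$. On compact subsets of $\rho\BD^n$, the function $\widehat u$ is a decreasing limit of continuous plurisubharmonic functions on $\BC^n$: mollify, and then take the maximum with a large multiple of $|z|_\infty-\rho_1$, where $\rho_1$ is slightly smaller than $\rho$. Hence $\widehat u(c)\leq\int\widehat u\wrt\mu\leq\int u\wrt\mu$. By the Hahn--Banach theorem, \emph{$\mu$ belongs to the weak$^*$ closed convex hull of the measures $\mu_\psi$, where $\psi$ runs over the discs in $\rho\BD^n$ with centre $c$.}

The first lemma is a variant of results in \cite{P,BS}, and is proved by the same method.

\begin{lemma}\label{l: realisation}
Suppose that $\rho<1$, that $\psi$ is a disc in $\rho\BD^n$, and that $(\nu_\zeta)_{\zeta\in\BT}$ is a weak$^*$ continuous family of Jensen measures supported in $\rho\BD^n$, where $\nu_\zeta$ has centre $\psi(\zeta)$. Then there exist discs $\psi_i$ in $\rho\BD^n$, with centre $\psi(0)$, such that $\psi_i$ tends to $\psi$ locally uniformly in $\BD$ and $\mu_{\psi_i}$ tends weak$^*$ to $\nu:=\int\nu_\zeta\wrt\sigma(\zeta)$.
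\end{lemma}

\begin{proof}
Fix $\vep>0$ and a finite set $\mathcal U$ of continuous functions on $\rho\cD^n$. Call two measures $\vep$-close if the integrals of each $u$ in $\mathcal U$ differ by less than $\vep$.

For each $\zeta_0$ in $\BT$ there are discs $\gamma_1,\ldots,\gamma_k$ in $\rho\BD^n$, with centre $\psi(\zeta_0)$, such that $k^{-1}\sum_i\mu_{\gamma_i}$ is $\vep$-close to $\nu_{\zeta_0}$. For $\zeta$ in a neighbourhood of $\zeta_0$, the translates $\psi(\zeta)-\psi(\zeta_0)+\gamma_i$ are discs in $\rho\BD^n$, their pull-back measures are $\vep$-close to $\mu_{\gamma_i}$, and $\nu_\zeta$ is $\vep$-close to $\nu_{\zeta_0}$.

Partition $\BT$ into finitely many arcs, each contained in one of these neighbourhoods, and divide each arc into the corresponding number $k$ of equal parts. On the $i$th part define
$$
g(\zeta,s):=\psi(\zeta)-\psi(\zeta_0)+\gamma_i\bigl(\chi(\zeta)\,s\bigr).
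$$
Here $\chi:\BT\to[0,1]$ is continuous, vanishes at all the division points, and equals $1$ off a set of small measure. Then $g$ maps $\BT\times\cD$ continuously into $\rho\BD^n$. If the exceptional set is small enough, then the image under $g$ of the Haar measure of $\BT^2$ is $4\vep$-close to $\nu$.

Observe that $g(\zeta,s)=\psi(\zeta)+\sum_{l=1}^Lg_l(\zeta)\,s^l$, with $g_l$ continuous. The two properties just stated persist if we replace each $g_l$ by a nearby trigonometric polynomial. Then, for $N$ large, $\zeta\mapsto g(\zeta,\zeta^N)$ is a polynomial with value $\psi(0)$ at $0$. It is a disc in $\rho\BD^n$, by the maximum principle, and it tends to $\psi$ locally uniformly in $\BD$ as $N$ tends to $\infty$. Finally, $(\zeta,\zeta^N)$ becomes equidistributed in $\BT^2$, so the pull-back measure of this disc is eventually $4\vep$-close to $\nu$. A diagonal argument completes the proof.
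\end{proof}

For an $n$-tuple $N$ of positive integers, set $\pi_N(z):=(z_1^{N_1},\ldots,z_n^{N_n})$. If all the $N_j$ are equal to $M$, we write $\pi_M$. The \emph{lift} $\mu^N$ of a measure $\mu$ is the unique measure whose image under $\pi_N$ is $\mu$ and which is invariant under multiplication by the finite group $\pi_N^{-1}(1,\ldots,1)$.

\begin{lemma}\label{l: lift}
Suppose that $\mu$ is a Jensen measure with centre $0$. The following hold:
\begin{enumerate}
\item[(i)] $\mu^N$ is a Jensen measure with centre $0$;
\item[(ii)] $Q_{\mu^N}\leq Q_\mu\circ\pi_N$;
\item[(iii)] $\int P_b(z_j)\wrt\mu(z)\leq1$ for every $j$ and every $b$ in $\BD$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u$ is continuous and plurisubharmonic, then its average over the fibres of $\pi_N$ is continuous, and plurisubharmonic off the coordinate hyperplanes, hence everywhere. This gives (i).

It suffices to check (ii) in one variable, where it follows from
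$$
\frac1N\sum_{\omega^N=1}P_a(\omega z)
=\frac{(1-|a|^2)\sum_{l=0}^{N-1}|az|^{2l}}{|1-\bar a^Nz^N|^2}
\leq P_{a^N}(z^N).
$$

Finally, $P_b(z_j)$ is majorised by $\Re\bigl[(1+\bar bz_j)/(1-\bar bz_j)\bigr]$, which is pluriharmonic and equals $1$ at the origin. This gives (iii).
\end{proof}

The last lemma decomposes an approximate lift of $\mu$ into Jensen measures that are concentrated near their centres. These pieces may then be recombined with different weights.

\begin{lemma}\label{l: pieces}
Suppose that $\mu$ is a Jensen measure with centre $0$, that $U$ is open, and that $K(\mu)<\kappa$ and $\mu(U)>\beta$. Then there exists $\delta$ in $(0,1)$ with the following property. For each positive integer $M$, with $r:=\delta^{1/M}$, there is a measurable family $(\Lambda_z)_{z\in r\BT^n}$ of Jensen measures, supported in a common compact subset of $\BD^n$, such that $\Lambda_z$ has centre $z$ and
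\begin{enumerate}
\item[(i)] the measure $\Lambda:=\int\Lambda_z\wrt\sigma_r(z)$ satisfies $K(\Lambda)<\kappa$ and $\Lambda\bigl(\pi_M^{-1}(U)\bigr)>\beta$;
\item[(ii)] $\iint|w-z|\wrt\Lambda_z(w)\wrt\sigma_r(z)$ tends to $0$ as $M$ tends to $\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l: realisation} to the zero disc and the constant family $\nu_\zeta=\mu$. By Remark~\ref{r: continuity}, and because $U$ is open, we obtain a disc $\psi$ with centre $0$ such that $K(\psi)<\kappa$ and $\mu_\psi(U)>\beta$. Denote by $\tau$ the law of $\delta\omega+\psi(\zeta)$, where $(\omega,\zeta)$ is uniformly distributed in $\BT^n\times\BT$. If $\delta$ is small, then $\tau$ is a Jensen measure with centre $0$, $K(\tau)<\kappa$ and $\tau(U)>\beta$.

Let $(B_t)$ be a planar Brownian motion started at $0$, and let $T$ be its exit time from $\BD$. For $z$ in $r\BT^n$ and $t\leq T$, set
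$$
X_t:=\pi_M(z)+\psi(B_t).
$$
Each coordinate of $X_t$ is a polynomial in $B_t$ that does not vanish at $0$. Brownian motion avoids the finitely many zeros of this polynomial. Hence, almost surely, there is a continuous branch $Y_{t,j}$ of $\log(X_{t,j}/X_{0,j})$ on $[0,T]$, with $Y_{0,j}=0$. Define
$$
Z_{t,j}:=z_j\exp(Y_{t,j}/M),
$$
and let $\Lambda_z$ be the law of $Z_T$.

Since $\pi_M(Z_t)=X_t$, the process $Z$ stays in a compact subset of $\BD^n$ that does not depend on $z$. Locally $Z_t$ is a holomorphic function of $B_t$. By It\^o's formula, if $u$ is smooth and plurisubharmonic near that compact set, then $u(Z_{t\wedge T})$ is a bounded local submartingale, whence $u(z)\leq\int u\wrt\Lambda_z$. By mollification, $\Lambda_z$ is a Jensen measure with centre $z$.

Now let $z$ be distributed according to $\sigma_r$, independently of $B$. Then $\pi_M(z)$ is distributed according to $\sigma_\delta$, so that $X_T$ has law $\tau$. Multiplying the coordinates of $z$ by $M$th roots of unity multiplies those of $Z_T$ by the same factors. Thus $\Lambda$ is the lift of $\tau$ under $\pi_M$, and (i) follows from Lemma~\ref{l: lift}~(ii). The law of $Y_T$ does not depend on $M$. Therefore the bounded variable $Z_T-z$ tends to $0$ in probability, and (ii) follows.
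\end{proof}

\section{On the failure of the box condition}\label{s: failure}

In this section we show that neither the restriction on the exponent nor that on the dimension can be removed from Theorem~\ref{t: main}.

\begin{theorem}\label{t: failure}
The following hold:
\begin{enumerate}
\item[(i)] there exists a holomorphic self-map $\vp$ of $\BD^2$ such that $K_\infty(\vp)=0$ and $C_\vp$ is unbounded on $H^p(\BD^2)$ for every $p$ in $(0,2)$. This operator is compact on $H^p(\BD^2)$ for every $p$ in $[2,\infty)$;
\item[(ii)] if $n\geq3$, then there exists a holomorphic self-map $\vp$ of $\BD^n$ such that $K_\infty(\vp)=0$ and $C_\vp$ is unbounded on $H^p(\BD^n)$ for every $p$ in $(0,\infty)$.
\end{enumerate}
\end{theorem}

The maps will be assembled from finite pieces. In what follows, polynomials are holomorphic and may take values in any Euclidean space $\BC^d$.

\begin{definition}
A \emph{block} in $\BD^n$ is a pair $(\mu,F)$, where $\mu$ is a Jensen measure with centre $0$ and $F$ is a polynomial, such that $K(\mu)<2$ and $\mu\{|F|>1\}>1/3$.
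\end{definition}

The next two lemmata produce blocks in which $F$ has small norm. As in Carleson's construction, each step of the first proof superposes two copies of the previous configuration, compressed in different variables, and each copy occupies half of the torus. The halves must be chosen so that the Jensen property survives. For this reason we obtain them from a union of orbits of the diagonal rotations.

\begin{lemma}\label{l: blocks 2}
There exists a sequence of blocks $(\mu_k,F_k)$ in $\BD^2$ such that $\mu_k\{|F_k|>1\}>2/3$, $\norm{F_k}{2}\leq3$, and $|F_k|$ tends to $0$ in measure on $\BT^2$. In particular, $\norm{F_k}{q}$ tends to $0$ for every $q<2$.
\end{lemma}

\begin{proof}
Set $\ell_0:=\e^{-4}$ and $\ell_{k+1}:=(1+\ell_k)^2/4$. Then $\ell_k\leq1$ and $\ell_{k+1}-\ell_k=(1-\ell_k)^2/4$, so that $\ell_k$ increases to $1$.

We \emph{claim} that for every $k$ and every $\vep$ in $(0,1/2)$ there exist a Jensen measure $\mu$ with centre $0$ and a polynomial $F$ such that
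\begin{equation}\label{f: claim}
\begin{gathered}
K(\mu)<1+\vep,\qquad\mu\{|F|>1\}>1-\vep,\\
\norm{F}{2}^2<4+\vep,\qquad\int_{\BT^2}\e^{-|F|^2}\wrt\sigma>\ell_k-\vep .
\end{gathered}
\end{equation}
The lemma follows from the claim, with $\vep=1/(k+3)$.

For $k=0$ we take the point mass at the origin and $F=2$. Assume that \eqref{f: claim} holds. We shall construct a pair that satisfies it with $k+1$ and $3\vep$ in place of $k$ and $\vep$. Since $\vep$ is arbitrary, this will prove the claim.

\smallskip
\emph{Step I: restriction to half of the torus.}
Denote by $E$ the set of all points $(t,t\theta)$, where $t$ is in $\BT$ and $\theta$ is in the closed upper half of $\BT$. Then $\sigma(E)=1/2$. Apply Lemma~\ref{l: pieces} with $U=\{|F|>1\}$, $\kappa=1+\vep$ and $\beta=1-\vep$, and define
$$
\lambda:=2\int_{rE}\Lambda_z\wrt\sigma_r(z).
$$
The measure $2\,\mathbf 1_{rE}\,\sigma_r$ is an average of the pull-back measures of the discs $t\mapsto r(t,t\theta)$. Hence it is a Jensen measure with centre $0$, and so is $\lambda$. Since $\lambda\leq2\Lambda$,
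\begin{equation}\label{f: lambda}
K(\lambda)<2+2\vep\qquad\hbox{and}\qquad\lambda\{|F\circ\pi_M|\leq1\}<2\vep .
\end{equation}
By Lemma~\ref{l: pieces}~(ii), $\lambda$ tends weak$^*$ on $\cD^2$ to $2\,\mathbf 1_E\,\sigma$ as $M$ tends to $\infty$.

Choose a scalar polynomial $\chi$ such that $|\chi|>1$ on $E$ and $|\chi|$ is close to $\mathbf 1_E$ in $L^2(\BT^2)$. It suffices to multiply a suitable trigonometric polynomial by a monomial. Set $G:=\chi\cdot(F\circ\pi_M)$. As $M$ tends to $\infty$, $\lambda\{|\chi|>1\}$ tends to $1$, and $(\zeta,\pi_M(\zeta))$ becomes equidistributed in $\BT^4$. Therefore
\begin{gather*}
\norm{G}{2}^2\longrightarrow\norm{\chi}{2}^2\,\norm{F}{2}^2,\\
\int_{\BT^2}\e^{-|G|^2}\wrt\sigma\longrightarrow
\iint\e^{-|\chi(\zeta)|^2|F(\eta)|^2}\wrt\sigma(\zeta)\wrt\sigma(\eta).
\end{gather*}
We fix first $\chi$, and then $M$, in such a way that
\begin{equation}\label{f: G}
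\begin{gathered}
\lambda\{|G|>1\}>1-3\vep,\qquad\norm{G}{2}^2<2+\vep,\\
\int_{\BT^2}\e^{-|G|^2}\wrt\sigma>\frac{1+\ell_k}{2}-\vep .
\end{gathered}
\end{equation}

\smallskip
\emph{Step II: superposition.}
For a positive integer $N$, define
$$
\mu':=\frac12\,\bigl(\lambda^{(N,1)}+\lambda^{(1,N)}\bigr)
\qquad\hbox{and}\qquad
F'(z):=\bigl(G(z_1^N,z_2),\,G(z_1,z_2^N)\bigr).
$$
By Lemma~\ref{l: lift}~(i), $\mu'$ is a Jensen measure with centre $0$. By \eqref{f: G}, $\mu'\{|F'|>1\}>1-3\vep$ and $\norm{F'}{2}^2<4+2\vep$. As $N$ tends to $\infty$, $(\zeta_1^N,\zeta_2,\zeta_1,\zeta_2^N)$ becomes equidistributed in $\BT^4$, whence
$$
\int_{\BT^2}\e^{-|F'|^2}\wrt\sigma\longrightarrow
\Bigl[\int_{\BT^2}\e^{-|G|^2}\wrt\sigma\Bigr]^2>\ell_{k+1}-2\vep .
$$

It remains to estimate $K(\mu')$. By Lemma~\ref{l: lift}~(ii),
\begin{equation}\label{f: two terms}
2\,Q_{\mu'}(a)\leq Q_\lambda(a_1^N,a_2)+Q_\lambda(a_1,a_2^N).
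\end{equation}
By Remark~\ref{r: continuity}, $Q_\lambda$ is uniformly continuous, and there exists $R<1$ such that $Q_\lambda(a)<\vep$ whenever $|a|_\infty>R$. For such $a$, one of the two terms on the right of \eqref{f: two terms} is less than $\vep$, and the other is less than $2+2\vep$, by \eqref{f: lambda}. Next, $Q_\lambda(0,b)$ and $Q_\lambda(b,0)$ are at most $1$, by Lemma~\ref{l: lift}~(iii). Thus, if $N$ is large, both terms are less than $1+\vep$ for all $a$ with $|a|_\infty\leq R$. Altogether $K(\mu')<1+3\vep$, and the claim is proved.
\end{proof}

The reflection used in the following proof appears also in \cite{CD}.

\begin{lemma}\label{l: blocks 3}
Suppose that $n\geq3$ and that $q$ is in $(1,\infty)$. Then there exist blocks $(\mu,F)$ in $\BD^n$ with $\norm{F}{q}$ arbitrarily small.
\end{lemma}

\begin{proof}
Let $(\mu_k,F_k)$ be as in Lemma~\ref{l: blocks 2}, and set $v_k:=\log(1+|F_k|^2)$. On $\BT^2$ the functions $v_k$ tend to $0$ in measure and are bounded in $L^{2q}$. Hence they tend to $0$ in $L^q$. Choose a real trigonometric polynomial $u$ with $v_k\leq u\leq v_k+1/k$ on $\BT^2$, and extend it to $\cD^2$ as a separately harmonic function. Since $v_k$ is plurisubharmonic, $u\geq v_k$ on $\cD^2$.

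Splitting $\BZ^2$ into four quadrants, we may write
$$
u(x,y)=\Re g_1(x,y)+\Re g_2(x,\bar y),
$$
where $g_1$ and $g_2$ are polynomials. By the theorem of M.~Riesz, $\norm{g_i}{q}\leq C_q\,\norm{u}{L^q(\BT^2)}$. Thus $G:=3\,(g_1,g_2)$ has arbitrarily small norm if $k$ is large. If $|F_k(x,y)|>1$, then $u(x,y)>\log2>2/3$, so that $|G|>1$ at one of the points $(x,y)$ and $(x,\bar y)$. Denote by $\tau$ the mean of $\mu_k$ and its image under $(x,y)\mapsto(x,\bar y)$. Then
$$
K(\tau)<2\qquad\hbox{and}\qquad\tau\{|G|>1\}>1/3 .
$$

The measure $\tau$ need not be a Jensen measure, and we use a third variable to remedy this. For $s<1$, let $\mu$ be the law of $t\,(x,y,s,0,\ldots,0)$, where $(x,y)$ has law $\tau$, and $t$ is independent and uniformly distributed in $\BT$. Clearly $\mu$ is a Jensen measure with centre $0$, and
$$
Q_\mu(a)\leq\int_\BT Q_\tau(\bar ta_1,\bar ta_2)\,P_{a_3}(st)\wrt\sigma(t)\leq K(\tau).
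$$
Denote by $D$ the degree of $G$, and set $F(z):=z_3^D\,G(z_1/z_3,z_2/z_3)$. This is a homogeneous polynomial, and $\norm{F}{q}=\norm{G}{q}$. Its modulus at $t\,(x,y,s,0,\ldots,0)$ does not depend on $t$, and tends to $|G(x,y)|$ as $s$ tends to $1$. By Fatou's lemma, $(\mu,F)$ is a block when $s$ is close to $1$.
\end{proof}

We can now prove Theorem~\ref{t: failure}.

\begin{proof}[Proof of Theorem~\ref{t: failure}]
We treat (i) and (ii) together. Let $p_*$ be $2$ if $n=2$, and $\infty$ if $n\geq3$. Fix a sequence $(q_l)_{l\geq1}$ in $(1,p_*)$ that increases to $p_*$. Starting with $\psi_0=0$, we shall construct discs $\psi_l$ in $\BD^n$ with centre $0$, polynomials $G_l$, and numbers $\beta_l$ in $(0,1)$, such that
\begin{equation}\label{f: induction}
Q_{\psi_l}\leq Q_{\psi_{l-1}}+2^{-l},\qquad
\mu_{\psi_l}\{|G_l|>1\}>\beta_l,\qquad
\norm{G_l}{q_l}\leq\beta_l^{\,l}/l .
\end{equation}
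Moreover, $\psi_l$ may be taken as close to $\psi_{l-1}$ as we wish on any given compact subset of $\BD$.

Suppose that $\psi_{l-1}$ is a disc in $\rho\BD^n$, with $\rho<1$. Denote by $\Pi_r(c,z)$ the product Poisson kernel of $r\BD^n$ with respect to $\sigma_r$. There exists $H\geq1$, depending only on $\rho$ and $n$, such that $H^{-1}\leq\Pi_r(c,z)\leq H$ whenever $c$ is in $\rho\BD^n$ and $(1+\rho)/2\leq r<1$. Set
$$
\alpha:=2^{-l-2}/H\qquad\hbox{and}\qquad\beta_l:=\alpha/(3H).
$$
By Lemma~\ref{l: blocks 2} or Lemma~\ref{l: blocks 3}, there is a block $(\mu,F)$ with $\norm{F}{q_l}\leq\beta_l^{\,l}/l$. Apply Lemma~\ref{l: pieces} with $U=\{|F|>1\}$, $\kappa=2$ and $\beta=1/3$, and take $M$ so large that $r\geq(1+\rho)/2$. Set $G_l:=F\circ\pi_M$, so that $\norm{G_l}{q_l}=\norm{F}{q_l}$. For $c$ in $\rho\BD^n$, the measure
$$
\lambda_c:=\int\Pi_r(c,z)\,\Lambda_z\wrt\sigma_r(z)
$$
is a Jensen measure with centre $c$. It depends continuously on $c$, and $H^{-1}\Lambda\leq\lambda_c\leq H\Lambda$.

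Let $\nu_\zeta$ be the sum of $\alpha\,\lambda_{\psi_{l-1}(\zeta)}$ and the mass $1-\alpha$ at the point $\psi_{l-1}(\zeta)$. The average $\nu$ of these Jensen measures satisfies
$$
Q_\nu\leq Q_{\psi_{l-1}}+2\alpha H=Q_{\psi_{l-1}}+2^{-l-1}
\qquad\hbox{and}\qquad
\nu\{|G_l|>1\}>\beta_l .
$$
Now we apply Lemma~\ref{l: realisation} in a polydisc $\rho'\BD^n$, $\rho'<1$, that contains all the supports. In view of Remark~\ref{r: continuity}, it provides the required disc $\psi_l$.

Once $\psi_l$ is chosen, there exist $s_l<1$ and $\vep_l>0$ such that
\begin{equation}\label{f: persists}
\sigma\bigl\{\zeta\in\BT:|G_l(\psi(s_l\zeta))|>1\bigr\}>\beta_l
\end{equation}
for every holomorphic map $\psi$ with $|\psi-\psi_l|\leq\vep_l$ on $s_l\cD$. We take each disc so close to the preceding one that $(\psi_l)$ converges locally uniformly, and that its limit $\psi$ satisfies \eqref{f: persists} for all $l$. Since $\psi(0)=0$, the maximum principle shows that $\psi$ maps $\BD$ into $\BD^n$. Define the self-map $\vp$ of $\BD^n$ by $\vp(z):=\psi(z_1)$.

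By \eqref{f: dilates} and \eqref{f: induction},
$$
Q_\vp=Q_\psi\leq\liminf_{i\to\infty}Q_{\psi_i}\leq Q_{\psi_l}+2^{-l}
$$
for every $l$. As $K_\infty(\psi_l)=0$, it follows that $K_\infty(\vp)=0$. When $n=2$ and $p\geq2$, the compactness of $C_\vp$ is then a consequence of Theorem~\ref{t: main}~(ii).

Finally, suppose that $0<p<p_*$. If $l$ is so large that $1/l\leq p\leq q_l$, then \eqref{f: induction} and \eqref{f: persists} imply that
$$
\norm{G_l\circ\vp}{p}\geq\beta_l^{1/p}\geq\beta_l^{\,l}\geq l\,\norm{G_l}{p}.
$$
If $C_\vp$ were bounded on $H^p(\BD^n)$, then the same bound would hold for vector valued polynomials. Indeed, it suffices to apply the scalar inequality to a linear combination of the components with independent standard complex Gaussian coefficients, and to take the expectation of the $p$th power. This contradicts the estimate above, and the proof is complete.
\end{proof}

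\end{document}
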